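\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corA}{Corollary A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cH}{H}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fr}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\ot}{\otimes}
\newcommand{\gr}{\mathrm{gr}}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.4em}

\begin{document}
\title[Murphy's law for maximal Cohen-Macaulay modules]
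{Murphy's law for maximal Cohen-Macaulay modules, and its failure in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to smooth factors, the versal deformation spaces of maximal Cohen-Macaulay modules over complex isolated Gorenstein singularities of each positive dimension. In every dimension except four, all singularities occur. In dimension four, exactly the critical loci of polynomials occur. For isolated hypersurface singularities of dimension at least four, the first answer holds in odd dimensions and the second in even dimensions.
\end{abstract}
\maketitle

\section{Introduction}

This article determines which singularities arise from deforming a maximal Cohen-Macaulay (MCM) module.

Let $A$ be a Cohen-Macaulay local algebraic $\C$-algebra with an isolated singularity and let $M$ be an MCM $A$-module. The deformation functor $\Def^A_M$ has a minimal versal base ring $R^M$, and $R^M$ is the completed local ring of a scheme of finite type \cite{vE}. R.~Ile \cite{Ile} compares such functors by means of the Cohen-Macaulay approximation of M.~Auslander and R.-O.~Buchweitz \cite{AB}. For an approximation $M\to N$ he gives a cohomological criterion for $\Def^A_N\to\Def^A_M$ to be smooth. Under a lifting condition he shows that the versal ring of an MCM module over a quotient of $A$ by a regular sequence is cut out of $R^M$ by linear forms. He also shows that, when $\dim A\geq 2$, the ring $A$ is itself the universal deformation ring of a module of finite projective dimension.

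These results leave open what the rings $R^M$ can be. Descriptions are available for special singularities, notably those of A.~Ishii for rational double points \cite{Ish} and of T.~S.~Gustavsen and Ile for cones over rational normal curves \cite{GI}. In the opposite direction, R.~Vakil \cite{Vak} proved that many moduli spaces in projective geometry satisfy \emph{Murphy's law}: every singularity appears on them, up to smooth factors. J.~Jelisiejew \cite{Jel} proved a version up to retraction for the Hilbert scheme of points. Such results do not settle the local question. If $A$ is a cone, projective geometry describes the graded deformations of $M$, while $R^M$ involves deformations of all degrees.

Two complete local $\C$-algebras have the same \emph{type} if they become isomorphic after finitely many power series variables are adjoined to each. A \emph{singularity type} is the type of the completed local ring of a $\C$-scheme of finite type at a closed point. It is \emph{critical} if it is the type of
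\[
\C[[t_1,\dots,t_r]]/(\partial h/\partial t_1,\dots,\partial h/\partial t_r)
\]
for a polynomial $h\in(t)^2$. We prove the following.

\begin{thmA}
Let $d\geq1$ and $d\neq4$. Every singularity type is the type of $R^M$ for an MCM module $M$ of rank $2^{\lfloor (d-1)/2\rfloor}$ over an isolated Gorenstein singularity $A$ of dimension $d$. If $d$ is odd, $A$ can be chosen to be a complete intersection, and a hypersurface if moreover $d\geq5$.
\end{thmA}

\begin{thmB}
The types of the rings $R^M$, for MCM modules $M$ over isolated Gorenstein singularities of dimension $4$, are exactly the critical types. The same holds for isolated hypersurface singularities of any fixed even dimension $d\geq4$.
\end{thmB}

The exception disappears without the Gorenstein condition.

\begin{corA}
For each $d\geq1$, the types of the rings $R^M$, for MCM modules $M$ over isolated Cohen-Macaulay singularities of dimension $d$, are exactly the singularity types.
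\end{corA}

Theorem B excludes very simple singularities.

\begin{corB}
Let $A$ be as in Theorem B. If $R^M$ is a reduced hypersurface ring then it is regular. In particular $R^M$ never has the type of the node $\C[[s,t]]/(st)$.
\end{corB}

The modules we construct come from Koszul matrix factorisations \cite{BGS,Dyc}, which are MCM approximations of complete intersection quotients. We arrange that deforming $M$ amounts to solving a single equation, in one or two unknowns, in an Artinian complete intersection. Macaulay duality allows us to prescribe the space of solutions. One unknown gives all critical loci, and two unknowns give all singularities. Pairs of variables are absorbed as in H.~Kn\"orrer's periodicity \cite{Kn}, and this is why parity matters. In even dimensions we then pass to a cyclic quotient, using the familiar fact that every scheme is locally a fixed locus in a critical locus; cf.\ \cite{JT}.

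The restriction in Theorem B comes from duality. In these cases the stable category of MCM modules is $3$-Calabi-Yau, so a formal potential is to be expected. To match the construction we need a polynomial one. We obtain it from a Chern-Weil form on the punctured spectrum, following the idea of holomorphic Chern-Simons theory \cite{Tho}. The integration of this form is modelled on an argument of C.~Brav, V.~Bussi and D.~Joyce \cite{BBJ}.

In our constructions $A$ depends on the given type. We do not determine the types over a fixed $A$, nor those over hypersurfaces of dimension at most $3$.

Section \ref{sec.pre} collects preliminaries. Section \ref{sec.eq} constructs the equations and Section \ref{sec.kos} turns them into modules. The existence statements are deduced in Section \ref{sec.real}. Section \ref{sec.obs} completes the proof of Theorem B. The ground field is $\C$, and a \emph{singularity} is the henselisation of a $\C$-algebra of finite type at a closed point.

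\section{Preliminaries}\label{sec.pre}

\subsection{Deformation functors}\label{sub.def}
Deformations are taken over local Artinian $\C$-algebras $R$ with residue field $\C$. Let $A$ be an isolated Cohen-Macaulay singularity and $M$ an MCM $A$-module. We use the following facts.
\begin{enumerate}
\item If the functor prorepresented by a complete noetherian local ring has a formally smooth map to $\Def^A_M$, then that ring is a power series ring over $R^M$ \cite{Sch}.
\item Write $R^M=\C[[t]]/I$ with $I\subseteq\fr n^2$, where $\fr n=(t)$. Send a linear form on $I/\fr nI$ to the obstruction to lifting the versal family along the corresponding extension of $R^M$. This map is injective, since a lifting would split the extension.
\item The minimal formal versal family is the completion of a finite module, flat over the base, over the henselisation of $A\ot R'$ for some singularity $R'$. See \cite[2.4]{vE}; a versal base can be cut down to a minimal one.
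\end{enumerate}

\subsection{The punctured spectrum}
Assume $d=\dim A\geq2$ and put $U=\Spec A\setminus\{\fr m_A\}$. Then $M|_U$ is a vector bundle.

\begin{lem}\label{lem.U}
\begin{enumerate}
\item Every deformation $\mc M$ of $M$ equals $\cH^0(U,\mc M)$.
\item Let $\mc E$ be a deformation of $M|_U$ over $R$. If $\cH^0(U,\mc E)\to M$ is surjective, then $\cH^0(U,\mc E)$ is a deformation of $M$.
\item If $d\geq3$ then $M$ and $M|_U$ have the same deformation functor, and $\Ext^i_A(M,M)\cong\cH^i(U,\mc End\,M)$ for $1\leq i\leq d-2$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) holds because the depth is at least $2$.

(ii) The functor $N\mapsto\cH^0(U,\mc E\ot_RN)$ on finite $R$-modules is left exact. By induction on the length of $N$, the map $\cH^0(U,\mc E)\ot_RN\to\cH^0(U,\mc E\ot_RN)$ is surjective. So the functor is exact and equals $\cH^0(U,\mc E)\ot_R-$.

(iii) We have $\cH^1(U,M)=0$, so (ii) always applies. The last statement follows from $\cH^i_{\fr m_A}(M)=0$ for $i<d$.
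\end{proof}

Fix an integer $p\geq1$. \emph{Graded} will mean $\Z/p$-graded, with all variables of the ambient space in degree $1$ and the base ring $R$ in degree $0$. For $p=1$ this is no condition. We write $\Def^{\gr}_M$ for the functor of graded deformations.

\begin{lem}\label{lem.gr}
Suppose that $A$ and $M$ are graded, that $d\geq2$, and that $M$ is generated by its degree zero part $M_0$. Then $A_0$ is an isolated Cohen-Macaulay singularity, $M_0$ is an MCM $A_0$-module of the same rank as $M$, and $\Def^{\gr}_M\cong\Def^{A_0}_{M_0}$.
\end{lem}

\begin{proof}
The group $\mu_p$ acts freely on $U$, with quotient the punctured spectrum $U_0$ of $A_0$. Hence $U_0$ is regular, and bundles on $U_0$ correspond to graded bundles on $U$, also in families. The modules $A_0$ and $M_0$ are direct summands of $A$ and $M$, so they have depth $d$.

The degree zero part of a graded deformation deforms $M_0$. Conversely, a deformation $\mc M_0$ of $M_0$ gives a graded deformation $\mc E$ of $M|_U$ with $\cH^0(U,\mc E)_0=\mc M_0$. Since $M_0$ generates $M$, Lemma \ref{lem.U}(ii) applies. By Lemma \ref{lem.U}(i) the two constructions are inverse.
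\end{proof}

\subsection{Koszul factorisations}\label{sub.kos}
Let $B$ be a Cohen-Macaulay local ring and $f=\sum_{i=1}^ka_ib_i$ a non-zero divisor, with $k\geq2$ and $a_i,b_i\in\fr m_B$. On $E=\bigwedge B^k$ let $\iota_i$ and $\varepsilon_i$ denote contraction and multiplication by the $i$th basis vector. Put
\[
D=\sum_i(a_i\iota_i+b_i\varepsilon_i),\qquad M=\coker(D\colon E^{\mathrm{odd}}\to E^{\mathrm{even}}).
\]
Then $D^2=f$, and $M$ is an MCM module over $A=B/(f)$. It is free of rank $2^{k-2}$ at every point where some $a_i$ or $b_i$ is a unit.

Lifting the $B$-free resolution of $M$ shows that every deformation of $M$ over $R$ comes from an odd operator on $E\ot R$ which lifts $D$ and has square $f$. Such an operator can be chosen to lift a given one over a quotient of $R$. If all $a_i$ and $b_i$ have degree $1$, then $M$ is generated in degree $0$, and graded deformations come from operators with entries of degree $1$.

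\begin{lem}\label{lem.end}
The complex $\End_B(E)$, with differential the supercommutator $[D,-]$, is the Koszul complex of $B$ on the $2k$ elements $a_i,b_i$, graded by parity. Its degree one part is spanned by the $\iota_i$ and $\varepsilon_i$.
\end{lem}

\begin{proof}
The ordered square-free monomials in the $\iota_i$ and $\varepsilon_i$ form a basis. The differential is an odd derivation with $[D,\iota_i]=b_i$ and $[D,\varepsilon_i]=a_i$.
\end{proof}

\section{Equations over an Artinian complete intersection}\label{sec.eq}

Let $n\geq4$, $P=\C[y_1,\dots,y_n]$ and $\fr m=(y_1,\dots,y_n)$. Given exponents $\ell_1,\dots,\ell_n$, put
\[
\fr k=(y_1^{\ell_1},\dots,y_n^{\ell_n}),\qquad O=P/\fr k,\qquad \Pi=\prod_iy_i^{\ell_i-1},\qquad \Sigma=\deg\Pi .
\]
Write $[\mu]u$ for the coefficient of a monomial $\mu$ in $u\in O$. The pairing $\langle u,w\rangle=[\Pi](uw)$ is perfect, and $\langle\Pi/\mu,w\rangle=[\mu]w$. Let $O_1$ be the part of $O$ of degree $1$ modulo $p$.

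We fix the following data:
\begin{itemize}
\item an integer $e\in\{1,2\}$;
\item a polynomial $h=\sum h_\alpha t^\alpha\in(t_1,\dots,t_r)^2$, homogeneous of weight $\tau\in\Z/p$ for weights $\delta_i\in\Z/p$ of the $t_i$;
\item a subset $T\subseteq\{1,\dots,r\}$, which is the whole set if $e=1$.
\end{itemize}

\begin{prop}\label{prop.eq}
There is a constant $C$ with the following property. If all $\ell_i>C$ and $\Sigma\equiv\tau+3 \pmod p$, there is a polynomial $F_0\in P[x_1,\dots,x_e]$ such that:
\begin{enumerate}
\item $F_0$ lies in the ideal $(x)$, has degree $2$ modulo $p$, and has coefficients in $\fr m^{\Sigma-C}$.
\item If $v\in O^e\ot R$ and $F_0(v)=0$ in $O\ot R$, then $[1]v_j=0$ for all $j$.
\item The functor
\[
H(R)=\{v\in (O_1)^e\ot\fr m_R\mid F_0(v)=0\}
\]
is prorepresented by a power series ring over
\[
\C[[t]]\big/\big((\partial h/\partial t_i)_{i\in T},\ (t_i)_{\delta_i\neq0}\big).
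\]
\end{enumerate}
\end{prop}

\begin{proof}
Choose $N\geq\max(2,\deg h)$. Choose monomials $\gamma_1,\dots,\gamma_r$ in $y_1,y_2$ such that the exponent of $y_1$ in $\gamma_i$ is $Np(N+1)^i$, such that $\deg\gamma_i\equiv1+\delta_i$, and such that any two of the degrees differ by less than $p$. Then
\begin{equation}\label{eq.sidon}
\gamma^\beta\mid\gamma^\alpha\ \text{ and }\ |\alpha|=|\beta|\leq N\quad\Longrightarrow\quad\alpha=\beta .
\end{equation}
Indeed, the quotient has degree less than $Np$, while its $y_1$-exponent is a multiple of $Np$. So that exponent is zero, and we compare digits in base $N+1$.

Let $L$ exceed the degrees of all $\gamma^\alpha$ with $|\alpha|\leq N$. Define ideals of $\C[y_1,y_2]$ by
\[
\fr a_1=(\gamma_1,\dots,\gamma_r)+(y_1,y_2)^L,\qquad \fr a_2=(\gamma_i\mid i\in T)+(y_1,y_2)^L .
\]
For each $j\leq e$ and each monomial $\nu$ in $y_1,y_2$ outside $\fr a_j$, choose a non-constant monomial $\mu_{j\nu}$ in $y_3,y_4$ with $\deg(\nu\mu_{j\nu})\equiv\tau+2$. We require that none of the $\mu_{j\nu}$ divides another. This is achieved by letting the exponents of $y_3$ increase while those of $y_4$ decrease. Let $C$ bound the degrees of the $\nu\mu_{j\nu}$ and of the $\gamma^\alpha$ with $|\alpha|\leq N$. Put
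\[
c_j=\sum_{\nu\notin\fr a_j}\frac{\Pi}{\nu\mu_{j\nu}},\qquad
G(x_1)=\sum_\alpha\frac{\alpha!\,h_\alpha}{(|\alpha|-1)!}\,\frac{\Pi}{\gamma^\alpha}\,x_1^{|\alpha|-1},\qquad
F_0=\sum_{j\leq e}c_jx_j+G(x_1).
\]
Counting degrees gives (i).

Write $O=O'\oplus O''$, where $O'$ is spanned by the monomials in $y_1,y_2$ and $O''$ is the ideal $(y_3,\dots,y_n)$. Decompose elements accordingly as $u=u'+u''$, and regard the $\fr a_j$ as ideals of $O'$. The coefficients of $G$ annihilate $O''$. Hence $G(v_1)=G(v_1')$ and $\langle G(v_1),O''\rangle=0$. By the choice of the $\mu_{j\nu}$,
\[
\langle F_0(v),\mu_{j\nu}\rangle=[\nu]v_j .
\]
So $F_0(v)=0$ forces $v_j'\in\fr a_j\ot R$ for all $j$. This proves (ii).

Assume now that $v_j'\in\fr a_j\ot R$. Since $c_j\fr a_j=0$, the equation becomes
\begin{equation}\label{eq.lin}
\sum_jc_jv_j''=-G(v_1').
\end{equation}
An element $u\in O$ orthogonal to $O''$ lies in $\sum_jc_jO''$ if and only if it is orthogonal to $\fr a_e$. The condition is necessary because each $c_j$ annihilates $\fr a_e$. It is sufficient because the elements orthogonal to both $O''$ and $\fr a_e$ are spanned by the $\Pi/\nu=c_e\mu_{e\nu}$ with $\nu\notin\fr a_e$. Thus \eqref{eq.lin} is solvable if and only if
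\begin{equation}\label{eq.orth}
\langle G(v_1'),\fr a_e\rangle=0 .
\end{equation}

To evaluate this, put
\[
\Phi(u)=\sum_\alpha\frac{\alpha!\,h_\alpha}{|\alpha|!}\,[\gamma^\alpha]\big(u^{|\alpha|}\big).
\]
The derivative of $\Phi$ at $u$ in the direction $w$ is $\langle G(u),w\rangle$. By \eqref{eq.sidon} and the choice of $L$, a product of $|\alpha|$ monomials of $\fr a_1$ equals $\gamma^\alpha$ only if the factors are the $\gamma_i$ with multiplicities $\alpha_i$. Hence for $u\in\fr a_1\ot R$ we have
\[
\Phi(u)=h(t_1,\dots,t_r),\qquad\text{where } t_i=[\gamma_i]u .
\]
Now $\gamma_i\in\fr a_e$ exactly when $i\in T$. So \eqref{eq.orth} says that $\partial h/\partial t_i=0$ for $i\in T$.

Finally let $v$ have degree $1$. Then $t_i=0$ when $\delta_i\neq0$, and the other $t_i$ are independent coordinates of $v_1'$. The remaining coordinates of the $v_j'$ are unconstrained. The left side of \eqref{eq.lin} is a constant, homogeneous linear map. A homogeneous linear section over its image therefore identifies the solutions $v''$ with the degree $1$ part of its kernel, tensored with $\fr m_R$. This proves (iii).
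\end{proof}

\section{Deforming Koszul factorisations}\label{sec.kos}

Keep the notation of Section \ref{sec.eq}. Let $m\geq0$ satisfy $d:=2m+e-1\geq1$, and take $n=\max(4,2m)$. In addition to the hypotheses of Proposition \ref{prop.eq}, assume that
\begin{equation}\label{eq.ell}
\ell_i\in\{\ell,\ell+1\}\text{ for some }\ell\geq C+4,\qquad \ell_i\equiv1\pmod p\ \text{ for } i\leq2m .
\end{equation}

\begin{thm}\label{thm.vers}
There exist
\begin{itemize}
\item a graded isolated complete intersection singularity $A$ of dimension $d$, defined in $n+e$ variables by equations of degrees $\ell_{2m+1},\dots,\ell_n$ and $2$ modulo $p$;
\item a graded MCM $A$-module $M$ of rank $2^{m+e-2}$, generated in degree $0$;
\item a formally smooth map $H\to\Def^{\gr}_M$.
\end{itemize}
\end{thm}

We first construct $A$ and a family of operators. Put $s=\lfloor\Sigma/2\rfloor+1$. Since $\Sigma\geq4\ell-4$, we have $s\geq\ell+1$ and $\Sigma-C\geq s+\ell+1$. Every monomial of degree greater than $\Sigma$ lies in $\fr k$, so
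\begin{equation}\label{eq.deep}
\fr m^{2s}\subseteq\fr k\fr m^s,\qquad \fr k\cap\fr m^{\Sigma-C}\subseteq\fr k\fr m^s .
\end{equation}

Choose integers $N_0,\dots,N_n\geq2s$ with $N_0\equiv1$ and $N_i\equiv\ell_i$ modulo $p$. Let $z$ run through the $n+e$ variables $y_i,x_j$. Let $q_i$ be $y_i^{\ell_i}$ plus a general linear combination of the $z^{N_i}$. Let $F$ be $F_0$ plus a general linear combination of the $x_jz^{N_0}$. Henselising at the origin, define
\[
B=\C[y,x]^{\mathrm h}/(q_{2m+1},\dots,q_n),\qquad f=\sum_{i=1}^mq_{2i-1}q_{2i}+F,\qquad A=B/(f).
\]
By \eqref{eq.deep} and Nakayama's lemma, $(q_1,\dots,q_n,x)=(\fr k,x)$ near the origin. Hence $B$ is a complete intersection, and $q_1,\dots,q_{2m},x_1,\dots,x_e$ is a $B$-regular sequence with quotient $O$.

\begin{lem}\label{lem.iso}
The ring $A$ is an isolated complete intersection singularity of dimension $d$.
\end{lem}

\begin{proof}
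Let the chosen coefficients vary. At a point other than the origin, the values of $q_1,\dots,q_n$ can be varied independently. So can the value of $F$ if $x\neq0$. Hence $(q_{2m+1},\dots,q_n,f)$ is a submersion in the direction of the coefficients at all points other than the origin where $x_1,\dots,x_e,q_1,\dots,q_{2m}$ do not all vanish. By generic smoothness, for general coefficients its zero scheme is smooth of dimension $d$ at such points. The remaining points of the zero scheme satisfy $x=q_1=\dots=q_n=0$, and the origin is isolated among them.
\end{proof}

Let $\mc V$ be the completed local ring at $0$ of the vector space $(\fr mO\cap O_1)^e$, with maximal ideal $\fr n$. By Proposition \ref{prop.eq}(ii), $H$ is the closed subfunctor of the functor prorepresented by $\mc V$ on which $F_0(v)=0$. We represent elements of $O$ by polynomials with no term in $\fr k$. Let $v$ be the universal point, and let $\kappa(v)$ be the polynomial representing $F_0(v)$. Tensor products with $\mc V$ and its ideals are completed $\fr n$-adically.

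\begin{lem}\label{lem.fam}
There are elements $\eta_1,\dots,\eta_{2m}\in B\ot\fr n$ and $g_1(v),\dots,g_e(v)\in B\ot\mc V$, all of degree $1$, such that
\begin{equation}\label{eq.fam}
\sum_{i=1}^m(q_{2i-1}+\eta_{2i-1})(q_{2i}+\eta_{2i})+\sum_{j=1}^e(x_j-v_j)\,g_j(v)=f-\kappa(v).
\end{equation}
\end{lem}

\begin{proof}
We work over the henselisation of $P$ at $\fr m$, and denote the substitution $x=v$ by a bar. Since $v$ has no constant term in $y$, we have $\bar q_i\equiv y_i^{\ell_i}$ and $\bar F\equiv F_0(y,v)$ modulo $\fr m^{2s}$. By \eqref{eq.deep}, the $\bar q_i$ are obtained from the $y_i^{\ell_i}$ by an invertible matrix. By \eqref{eq.deep} and Proposition \ref{prop.eq}(i),
\[
\bar F-\kappa(v)\in\fr k\fr m^s\ot\fr n .
\]

We solve
\[
\sum_{i=1}^m(\bar q_{2i-1}+\eta_{2i-1})(\bar q_{2i}+\eta_{2i})\equiv\bar f-\kappa(v)\pmod{\bar q_{2m+1},\dots,\bar q_n}
\]
with $\eta_i\in\fr m^s\ot\fr n$ by successive approximation, starting from $\eta_i=0$. Suppose the error lies in $\fr k\fr m^s\ot\fr n^k$. Write it as $\sum_{i=1}^n\bar q_i\zeta_i$ with homogeneous $\zeta_i\in\fr m^s\ot\fr n^k$. For $i\leq m$, add $\zeta_{2i}$ to $\eta_{2i-1}$ and $\zeta_{2i-1}$ to $\eta_{2i}$. Modulo $\bar q_{2m+1},\dots,\bar q_n$, the new error lies in
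\[
\fr m^{2s}\ot\fr n^{k+1}\subseteq\fr k\fr m^s\ot\fr n^{k+1}.
\]
So the process converges.

The element $f-\kappa(v)-\sum(q_{2i-1}+\eta_{2i-1})(q_{2i}+\eta_{2i})$ now vanishes in $(B\ot\mc V)/(x-v)$. It is homogeneous of degree $2$, which gives the $g_j(v)$.
\end{proof}

Let $D(v)$ be the operator of Section \ref{sub.kos} attached to the $m+e$ products in \eqref{eq.fam}, with the first factors as the $a_i$. Then
\[
D(v)^2=f-\kappa(v).
\]
Put $D=D(0)$ and $g_j=g_j(0)$, and let $M$ be the corresponding $A$-module. We have $F=\sum x_jg_j$ in $B$, and $x$ is a regular sequence. So the image of $g_j$ in $O$ is the coefficient of $x_j$ in $F_0$. The entries of $D$ generate an $\fr m_B$-primary ideal, so $M$ has rank $2^{m+e-2}$.

\begin{rem}
Up to free summands, $M$ is the MCM approximation of the Cohen-Macaulay $A$-module $B/(q_1,q_3,\dots,q_{2m-1},x)$; cf.\ \cite{Eis,Dyc}.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm.vers}]
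For $v\in H(R)$ we have $D(v)^2=f$. This defines a map $H\to\Def^{\gr}_M$, and it remains to prove that it is formally smooth. By Lemma \ref{lem.end} and the regularity of $q_1,\dots,q_{2m},x$, the cohomology of $\End_B(E)$ is the Koszul homology $\cH_*(g_1,\dots,g_e;O)$. Since $e\leq2$, its odd part is $\cH_1$.

Let $R'\to R$ be a surjection with kernel $\fr j$ annihilated by $\fr m_{R'}$. Let $v\in H(R)$, and let $D'$ be an odd operator over $R'$, with entries of degree $1$, which lifts $D(v)$ and has square $f$. We must find a lifting of $v$ in $H(R')$ whose operator is conjugate to $D'$ by a lifting of the identity.

Choose any lifting $v'\colon\mc V\to R'$ of $v$. Then $D'-D(v')=\xi$ lies in $\End_B(E)\ot\fr j$, and squaring gives
\[
[D,\xi]=\kappa(v')\cdot\mathrm{id}.
\]
A diagonal entry of this equation shows that $\kappa(v')$ lies in the ideal generated by the entries of $D$, tensored with $\fr j$. Reducing to $O$ we obtain $F_0(v')=-\sum g_jw_j$ for some $w\in(O_1)^e\ot\fr j$. Then
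\[
F_0(v'+w)=F_0(v')+\sum g_jw_j=0 .
\]
After replacing $v'$ by $v'+w$ we may therefore assume that $v'\in H(R')$. Now $\xi$ is a cocycle.

Let $w\in(O_1)^e\ot\fr j$ be any solution of $\sum g_jw_j=0$. Then $v'+w\in H(R')$. The cocycle $D(v'+w)-D(v')$ is a linear combination of the $\iota_i$ and $\varepsilon_i$. The generator whose differential is $g_j$ has coefficient $-w_j$, by \eqref{eq.fam}. So the class of this cocycle in $\cH_1(g;O)\ot\fr j$ is the class of $-w$.

We can therefore choose $w$ so that $D(v'+w)-D(v')$ is cohomologous to $\xi$. Then $D'-D(v'+w)=[D,\zeta]$ for an even $\zeta\in\End_B(E)\ot\fr j$ with entries of degree $0$. The automorphism $1+\zeta$ conjugates one operator into the other.
\end{proof}

\section{Realisation of singularity types}\label{sec.real}

\begin{prop}\label{prop.crit}
Let $d\geq4$ be even. Every critical type is the type of $R^M$ for an MCM module over an isolated hypersurface singularity of dimension $d$.
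\end{prop}

\begin{proof}
Apply Theorem \ref{thm.vers} to the given polynomial $h$, with $p=1$, $e=1$ and $m=d/2$. Since $n=2m$, the ring $A$ is a hypersurface. The conclusion follows from Proposition \ref{prop.eq}(iii) and Section \ref{sub.def}(i).
\end{proof}

\begin{proof}[Proof of Theorem A and Corollary A]
Represent the given type by $\C[[t]]/(\varphi_1,\dots,\varphi_c)$ with polynomials $\varphi_j\in(t)$. Introduce variables $u_1,\dots,u_c$ and put
\[
h(t,u)=\sum_ju_j\varphi_j(t).
\]

\emph{Odd $d$.} Take $p=1$, $e=2$ and $m=(d-1)/2$, and let $T$ index the variables $u_j$. Then $H$ is prorepresented by a power series ring over $\C[[t,u]]/(\varphi)$. Theorem \ref{thm.vers} gives the required module over a complete intersection. This is a hypersurface when $m\geq2$.

\emph{Even $d$.} Take $e=1$ and $m=d/2$. Choose $\ell\equiv1\pmod p$ large, and choose the other data as follows.
\[
\begin{array}{c|c|l|c}
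d & p & \text{exponents} & \tau\equiv\Sigma-3\\ \hline
2 & 3 & \ell_1=\ell_2=\ell_3=\ell,\ \ \ell_4=\ell+1 & 1\\
4 & 2 & \text{all }\ell_i=\ell & 1\\
\geq6 & d-1 & \text{all }\ell_i=\ell & -3
\end{array}
\]
In each case $\tau\neq0$ in $\Z/p$. Give the $t_i$ weight $0$ and the $u_j$ weight $\tau$, so that $h$ has weight $\tau$. Then $H$ is prorepresented by a power series ring over
\[
\C[[t,u]]\Big/\Big(\varphi_j,\ \sum_ju_j\frac{\partial\varphi_j}{\partial t_i},\ u_j\Big)=\C[[t]]/(\varphi).
\]
By Theorem \ref{thm.vers} and Lemma \ref{lem.gr}, the MCM $A_0$-module $M_0$ has the given type and has rank $2^{m-1}$.

Since $\mu_p$ acts freely on the punctured spectrum, $\omega_{A_0}=(\omega_A)_0$. By adjunction, $\omega_A$ is free on a generator of degree
\[
(n+1)-2-\sum_{i>2m}\ell_i .
\]
For $d=2$ this is $3-1-2\equiv0$, and for $d\geq6$ it is $d-1\equiv0$. So $A_0$ is Gorenstein in these cases, which proves Theorem A.

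The case $d=4$ supplies the remaining dimension in Corollary A. Conversely, every $R^M$ has a singularity type by Section \ref{sub.def}(iii).
\end{proof}

\begin{rem}
For $d=4$ this quotient is Gorenstein only if $p$ divides $3$, and then $\tau=0$. The next section shows that no other construction can do better.
\end{rem}

\section{Obstructions in even dimension}\label{sec.obs}

\begin{thm}\label{thm.pot}
Let $A$ be an isolated Gorenstein singularity of dimension $d=2m\geq4$. If $m\geq3$, assume that $A$ is a hypersurface. Then $R^M$ has critical type for every MCM $A$-module $M$.
\end{thm}

We first spread out the algebraic family of Section \ref{sub.def}(iii). It is defined on an \'etale neighbourhood in the product of a finite type model of $\Spec A$ with an affine scheme $X$. Here $X$ is of finite type and has a point $o$ with $\widehat{\mc O}_{X,o}=R^M$. After shrinking, the family is flat over $X$ with MCM fibres, so it is locally free away from the singular point of $A$. Replacing $X$ by an \'etale neighbourhood of $o$, we may complete along that point. This gives a finite module $\mc M$ over $\varprojlim_j(A/\fr m_A^j)\ot\mc O(X)$ which is locally free outside $V(\fr m_A)$.

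Shrink $X$ and embed it in a smooth affine scheme $V$ with \'etale coordinates $t_1,\dots,t_r$, so that $X$ and $V$ have the same tangent space at $o$. Let $I$ and $\fr n$ be the ideals of $X$ and $o$ in $\mc O(V)$. Let $\widehat{\mc O}$ be the $I$-adic completion of $\mc O(V)$.

\begin{lem}\label{lem.form}
There is a closed form $\vartheta=\sum\vartheta_i\,dt_i$ with $\vartheta_i\in I\widehat{\mc O}$ such that the $\vartheta_i$ span $I/\fr nI$.
\end{lem}

\begin{proof}
If $m=2$, put $A'=A$ and $f=0$, and read $f^{m-2}$ as $1$. If $m\geq3$, write $A=S/(f)$ with $S$ regular and put $A'=S/(f^{m-1})$. In both cases $A'$ is Gorenstein of dimension $d$, $A'/(f)=A$ and $f^{m-1}=0$ in $A'$. Multiplication by $f^{m-2}$ embeds $\cH^d_{\fr m_A}(A)$ in $\cH^d_{\fr m_{A'}}(A')$. Choose a $\C$-linear form $\rho$ on the latter module which is non-zero on the socle.

\emph{An affine model.} Let $z_1,\dots,z_d$ be a system of parameters of $A'$. Put
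\[
W=\varprojlim_j\,(A'/\fr m_{A'}^j)\ot(\mc O(V)/I^j),
\]
and let $J$ be the $I$-adic completion of $W[\xi_1,\dots,\xi_d]/(\sum z_i\xi_i-1)$. Modulo $I^j$, the spectrum of $J$ is an affine space bundle of relative dimension $d-1$ over the complement of $V(z)$ in $\Spec W/I^jW$. A vector bundle on this complement pulls back to a projective module with a canonical flat relative connection. The de Rham complex of that connection computes the cohomology of the bundle.

Let $\Omega^\bullet_\xi$ be the completed de Rham complex of $J$ relative to $W$. Modulo $I^j$ its top cohomology is $\cH^d_{\fr m_{A'}}(A')\ot\mc O(V)/I^j$. So $\rho$ induces an $\widehat{\mc O}$-linear map
\[
\rho\colon\Omega_\xi^{d-1}\longrightarrow\widehat{\mc O}
\]
which annihilates exact forms. The derivations $\partial/\partial t_i$ extend $A'$-linearly to $J$ by annihilating the $\xi_i$, and they commute with $\rho$. We use the bigraded de Rham complex $\Omega^\bullet_\xi\ot\bigwedge(dt_1,\dots,dt_r)$.

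\emph{The form.} The pullback of $\mc M$ to $J/(I,f)$ is projective. Lifting an idempotent matrix, we extend it to a projective $J$-module $\mc P$. Choose a connection $\nabla=\nabla_\xi+\nabla_t$ on $\mc P$ such that $\nabla_\xi$ reduces to the canonical flat connection modulo $(I,f)$. Write its curvature as $K=K_2+K_1+K_0$, where $K_i$ has degree $i$ in the $d\xi$'s.

The Chern-Weil form $\tr(K^m)$ is closed. Its component of bidegree $(d-1,1)$ is $m\tr(K_2^{m-1}K_1)$. The $t$-differential of this component is, up to sign, the $\xi$-differential of the component of bidegree $(d-2,2)$. Hence
\[
\vartheta=\rho\big(\tr(K_2^{m-1}K_1)\big)
\]
is a closed $1$-form over $\widehat{\mc O}$.

By the choice of $\nabla_\xi$ we have $K_2=f\chi+\kappa$, where $\kappa$ has coefficients in $I$. Since $f^{m-1}=0$, the form $K_2^{m-1}$ has coefficients in $I$, and so does $\vartheta$. More precisely,
\begin{equation}\label{eq.lead}
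K_2^{m-1}\equiv f^{m-2}\sum_{a+b=m-2}\chi^a\kappa\chi^b\pmod{I^2}.
\end{equation}

\emph{The leading term.} Reduce $K_1$ and $\chi$ modulo $(\fr n,f)$, and $\kappa$ modulo $(\fr nI,f)$. By the Bianchi identity and $I\subseteq\fr n^2$ these are cocycles. They have the following meaning, up to sign.
\begin{itemize}
\item The form $K_1$ is the derivative of the flat relative connection in the $t$-directions, so it represents the Kodaira-Spencer map. By minimality and Lemma \ref{lem.U}(iii), its components $\beta_1,\dots,\beta_r$ are a basis of $\cH^1(U,\mc End\,M)$.
\item For a linear form $\lambda$ on $I/\fr nI$, the class $\kappa_\lambda\in\cH^2(U,\mc End\,M)$ obtained from $\kappa$ is the curvature of a lifting of the flat relative connection along the corresponding extension of $R^M$. It is therefore the obstruction to lifting the versal bundle. By Section \ref{sub.def}(ii) and Lemma \ref{lem.U}(iii), $\kappa_\lambda\neq0$ if $\lambda\neq0$.
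\item For $m\geq3$, the class of $\chi$ is in the same way the obstruction to lifting $M|_U$ to $S/(f^2)$. This is the restriction of the Eisenbud operator in $\Ext^2_A(M,M)$. That operator is central and induces isomorphisms $\Ext^i_A(M,M)\cong\Ext^{i+2}_A(M,M)$ for $i\geq1$; see \cite{Eis,AS}.
\end{itemize}
Using Lemma \ref{lem.U}(iii) once more, we conclude that
\[
\chi^{m-2}\kappa_\lambda\in\cH^{d-2}(U,\mc End\,M)
\]
is non-zero for $\lambda\neq0$. By \eqref{eq.lead} and the centrality of $\chi$,
\[
\lambda(\vartheta_i)=\pm(m-1)\,\rho\big(f^{m-2}\tr(\chi^{m-2}\kappa_\lambda\,\beta_i)\big).
\]

Since $A$ is Gorenstein, local duality says that the trace pairing
\[
\cH^{d-2}(U,\mc End\,M)\times\cH^1(U,\mc End\,M)\longrightarrow\cH^{d-1}(U,\mc O_U)=\cH^d_{\fr m_A}(A)
\]
is a Matlis duality of modules of finite length. It remains perfect after composition with the form $\rho(f^{m-2}\,\cdot\,)$, which is non-zero on the socle. So for every $\lambda\neq0$ some $\lambda(\vartheta_i)$ is non-zero. This proves the lemma.
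\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.pot}]
We use R.~Hartshorne's comparison theorem \cite[IV.1.1]{Har}. The de Rham complex of the analytic formal completion of $V$ along $X$ resolves the constant sheaf $\C$, and it has the same hypercohomology as the de Rham complex of the algebraic formal completion.

Analytically, $\vartheta$ has local primitives on the formal completion. They are locally constant on $X_{\mathrm{red}}$, because $\vartheta$ has coefficients in $I$. The primitives which vanish on $X_{\mathrm{red}}$ are unique, so they glue. Thus the analytic class of $\vartheta$ is zero, and hence so is its algebraic class. As $X$ is affine, $\vartheta=d\hat g$ for some $\hat g\in\widehat{\mc O}$.

Choose $g\in\mc O(V)$ with $g\equiv\hat g\pmod{I^3}$. Then $\partial g/\partial t_i\equiv\vartheta_i\pmod{I^2}$. By Lemma \ref{lem.form} and Nakayama's lemma, $X$ is the critical scheme of $g$ near $o$.

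Embed $V$ as a closed subscheme of an affine space and extend $g$ to a polynomial. Near $o$, let $V$ be defined by polynomials $\psi_1,\dots,\psi_c$ with independent differentials. The critical scheme of the polynomial $g+\sum u_j\psi_j$, in the coordinates of the affine space and new variables $u_j$, projects isomorphically onto that of $g|_V$ near $o$. Translating the point above $o$ to the origin and subtracting a constant shows that $R^M$ has critical type.
\end{proof}

\begin{proof}[Proof of Theorem B and Corollary B]
Theorem B follows from Proposition \ref{prop.crit} and Theorem \ref{thm.pot}.

Being a reduced, non-regular hypersurface ring depends only on the type. Suppose such a type is critical. After splitting off the quadratic part of the potential, we have a power series $h\in(t)^3$ whose partial derivatives generate an ideal $(q)$, with $q\in(t)^2$ non-zero and square-free.

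The series $h$ vanishes on its reduced critical locus, so $h=qa$ for some $a$. Then $q$ divides $a\,\partial q/\partial t_i$ for all $i$. Since $q$ is square-free, it divides $a$. But then $h\in(q^2)$, and all partial derivatives of $h$ lie in $q\cdot(t)$. They cannot generate $(q)$, a contradiction.
\end{proof}

\end{document}
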